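\documentclass[a4paper,12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\usepackage[hidelinks]{hyperref}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\AAA}{\mathbb{A}}
\newcommand{\Qbar}{\overline{\mathbb{Q}}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\sE}{\mathsf{E}}
\newcommand{\abs}[1]{\lvert #1\rvert}
\newcommand{\norm}[1]{\lVert #1\rVert}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\covol}{covol}
\DeclareMathOperator{\Imag}{Im}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
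\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem*{definition}{Definition}

\title[G-functions and uniform boundedness of isogenies]{G-functions and uniform boundedness of isogenies for integral $j$-invariants in imaginary quadratic fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
This paper proves that, as $K$ runs through all imaginary quadratic fields, only finitely many algebraic integers occur as the $j$-invariant of an elliptic curve over~$K$ with a $K$-rational isogeny of prime degree.
This settles the quadratic isogenies conjecture, and Elkies's conjecture on quadratic $\QQ$-curves, for curves with potentially good reduction everywhere over imaginary quadratic fields.
It follows from an isogeny estimate, independent of the height, for elliptic curves whose $j$-invariants share a positive proportion of their poles.
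The proof uses relations between values of G-functions, from which $\pi$ is eliminated by comparing isogenies of very different heights.
\end{abstract}

\maketitle

\section{Introduction}

By a theorem of Mazur \cite{Maz78}, an elliptic curve over~$\QQ$ has no rational isogeny of prime degree greater than~$163$.
The \emph{quadratic isogenies conjecture} \cite[Conj.~1.1]{AKM} predicts that the degrees of rational cyclic isogenies of non-CM elliptic curves over quadratic fields are bounded by a constant which does not depend on the field.
It contains Elkies's conjecture \cite{Elk04} that $X_0^+(N)(\QQ)$ consists of cusps and CM points when $N$ is large.

Mazur's proof has two steps.
The first shows that the curve has potentially good reduction at odd primes.
The second deals with such curves by reducing to the class number one problem.
Its known extensions to other number fields bring in the arithmetic of the field, so the resulting bounds are not uniform.

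This paper obtains a uniform bound for curves with potentially good reduction everywhere, over all imaginary quadratic fields at once.
The tool is the method of Bombieri and Andr\'e \cite{Bom81,And89}, which restricts the algebraic points where values of G-functions satisfy an unexpected relation.

\subsection{Isogenies over imaginary quadratic fields}

An elliptic curve has potentially good reduction everywhere if and only if its $j$-invariant is an algebraic integer.

\begin{theorem}\label{thm:imaginary}
There is a finite set $\mathcal J\subset\Qbar$ with the following property.
Let $K$ be any imaginary quadratic field and let $E$ be an elliptic curve over~$K$ with $j(E)\in\cO_K$.
If $E$ has a $K$-rational isogeny of prime degree, then $j(E)\in\mathcal J$.

Furthermore, if $E$ does not have CM, then the degrees of its $K$-rational cyclic isogenies are bounded by an absolute constant.
\end{theorem}

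A \textbf{$\QQ$-curve} is an elliptic curve over $\Qbar$ which is isogenous to all its Galois conjugates.
Each non-cuspidal rational point of $X_0^+(N)$ gives rise to a $\QQ$-curve whose $j$-invariant has degree at most~$2$.

\begin{corollary}\label{cor:qcurves}
Only finitely many non-real quadratic algebraic integers are $j$-invariants of $\QQ$-curves.
\end{corollary}

\subsection{An isogeny estimate independent of the height}

For $j,j'$ in a number field~$K$, we measure the poles which they have in common by
\[
\kappa(j,j')=\sum_v\frac{[K_v:\QQ_v]}{[K:\QQ]}\log^+\min\{\abs{j}_v,\abs{j'}_v\},
\]
where $v$ runs over all places of~$K$.
This lies between $0$ and the smaller of the Weil heights $h(j)$, $h(j')$.
Theorem~\ref{thm:imaginary} is deduced from the following result.

\begin{theorem}\label{thm:main}
Let $d\in\ZZ_{\geq1}$ and $\varepsilon>0$.
There is a constant $c(d,\varepsilon)$ with the following property.
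Let $E$, $E'$ be isogenous elliptic curves over~$\Qbar$ whose $j$-invariants $j$, $j'$ satisfy
\[
[\QQ(j,j'):\QQ]\leq d,\qquad \kappa(j,j')\geq\varepsilon\, h(j).
\]
Then there is an isogeny $E\to E'$ of degree at most $c(d,\varepsilon)$.
\end{theorem}

The hypothesis on $\kappa$ holds automatically in several further situations.

\begin{corollary}\label{cor:further}
Let $d,s\in\ZZ_{\geq1}$.
\begin{enumerate}[(i)]
\item Let $E$ be a non-CM elliptic curve with integral $j$-invariant over an imaginary quadratic field~$K$.
A cyclic subgroup of~$E$ defined over an extension of~$K$ of degree at most~$d$ has order bounded in terms of~$d$ alone.
For all primes $p$ greater than an absolute constant, the image of the Galois representation on $E[p]$ contains $\SL_2(\FF_p)$ or lies in the normaliser of a non-split Cartan subgroup.
\item Let $E$ be an elliptic curve with integral $j$-invariant over a CM field of degree at most~$d$.
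If $E$ is isogenous over~$\Qbar$ to its complex conjugate, then there is such an isogeny of degree bounded in terms of~$d$ alone.
\item Let $K$ be a number field of degree at most~$d$ and let $S$ be a set of at most $s$ places of~$K$, containing the archimedean ones.
If $N$ has more than $s$ positive divisors and no prime factor $\leq c(d,1/s)$, then every point of $Y_0(N)(K)$ with $S$-integral $j$-invariant is a CM point.
\end{enumerate}
\end{corollary}

\subsection{Previous results on isogenies}

Momose \cite{Mom95} proved that only finitely many primes occur as degrees of rational isogenies over a \emph{fixed} quadratic field, other than an imaginary one of class number one.
Banwait and Derickx \cite{BD} obtained a bound depending only on the degree of the field, under a condition on the signature of the isogeny character.
Elkies's conjecture for $X_0^+(p^r)$ with $r\geq2$ was proved by Bilu, Parent and Rebolledo \cite{BP11,BPR13}.
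Hashimoto, Keller and Le Fourn \cite{HKL} proved integrality results for Atkin--Lehner quotients of non-squarefree level.
These results on Atkin--Lehner quotients do not cover prime level.

\subsubsection{Comparison of Theorem~\ref{thm:imaginary} with Runge's method}

The closest earlier work is that of Le Fourn \cite{LF16}, which follows the strategy of \cite{BP11}.
In the setting of Theorem~\ref{thm:imaginary}, with an isogeny of degree~$p$, Runge's method gives
\[
h(j(E))\ll\sqrt p
\]
\cite[\S3]{LF16}.
For non-CM curves, the isogeny estimate of Gaudron and R\'emond \cite{GR14} gives
\[
\sqrt p\ll 1+h(j(E)).
\]
These inequalities are compatible for every~$p$.
For $\QQ$-curves over a fixed imaginary quadratic field, Le Fourn reaches a contradiction by using additional level structure, prime to the degree of the $\QQ$-curve.
This leaves the degree itself unbounded.
Theorem~\ref{thm:imaginary} excludes the range $h(j(E))\asymp\sqrt p$ which these two inequalities leave open.

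Theorem~\ref{thm:main} may also be compared with David's bounds for torsion \cite{Dav91}, which become independent of the height when an archimedean place accounts for a fixed proportion of it.

\subsubsection{Comparison of Theorem~\ref{thm:imaginary} with the conjectures}

Our results fall short of the full conjectures in the following ways.
\begin{enumerate}
\item Theorem~\ref{thm:imaginary} does not cover real quadratic fields.
\item It does not cover non-integral $j$-invariants.
\end{enumerate}
In both cases there are at least two places at which $j$ and~$j'$ may be large, and they need not be large at the same place.
In addition, the proof is not effective.
As in Thue's theorem, it uses one hypothetical large solution to exclude much larger ones.

\subsection{The method and its sources}

An isogeny between two elliptic curves close to the cusp gives a bilinear relation between values of hypergeometric G-functions.
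At non-archimedean places the bilinear form vanishes.
At an archimedean place it equals an algebraic multiple of~$1/\pi$, as in Ramanujan's series.
These relations were used by Daw and Orr \cite{DO25}, following Andr\'e \cite[Ch.~X]{And89}.
We reprove the form which we need in section~\ref{sec:relations}.

Daw and Orr eliminate $\pi$ by using two isogenies at the same point of a fixed curve.
Here there is only one isogeny at each point, and the points range over a surface.
We show that a single sufficiently general relation involving~$\pi$ forces $\pi^{-2}$ to satisfy a weak form of the subspace theorem (Proposition~\ref{prop:subspace}).
A sequence of such relations of growing height then violates this property.

Several other ideas are borrowed.
Our auxiliary polynomials involve the coefficients of the relation as extra variables, which is close to Chudnovsky's graded Pad\'e approximations \cite{Chu84}.
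Matrix variables, and G-functions at pairs of Galois conjugate points, also appear in recent work on the Zilber--Pink conjecture; see \cite{Pap26} and the references there.
The zero estimate in section~\ref{sec:zero} uses generalised Wronskians, as in Roth's lemma, and an elementary instance of the idea behind Faltings's product theorem \cite{Fal91}.
The application of a subspace-type inequality to truncated power series is in the spirit of Corvaja and Zannier \cite{CZ02}.

\section{Definitions: Heights, G-functions and auxiliary polynomials}\label{sec:definitions}

This section fixes notation and introduces the G-functions which are used throughout the paper.

\subsection{Absolute values and heights}

We regard $\Qbar$ as a subfield of~$\CC$.
For a place $v$ of a number field~$K$, the absolute value $\abs{\cdot}_v$ extends a standard absolute value of~$\QQ$.
We write $d_v=[K_v:\QQ_v]/[K:\QQ]$, and $\CC_v$ for the completion of an algebraic closure of~$K_v$.
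For a tuple or matrix~$u$, let $\abs{u}_v$ be the maximum of the absolute values of its entries, and let
\[
h(u)=\sum_v d_v\log^+\abs{u}_v .
\]
The height of a polynomial, or of a matrix of polynomials, is the height of its tuple of coefficients.
An absolute value without subscript is the usual one on~$\CC$.

We use Siegel's lemma in the following form \cite[\S2.9]{BG06}.
A system of at most $n/2$ homogeneous linear equations in $n$ unknowns, with integer coefficients of absolute value at most $b\geq1$, has a non-zero integer solution bounded by~$nb$.

\subsection{G-functions}

Let $\sE_2,\sE_4,\sE_6\in 1+q\ZZ[[q]]$ be the usual Eisenstein series and put
\[
\delta(X)=X(1-432X).
\]
There is a unique $X(q)\in q+q^2\ZZ[[q]]$ with $\delta(X(q))=1/j(q)$.
Let $q(X)$ be its inverse series, and define
\[
F(X)=\sE_4(q(X))^{1/4},\qquad G(X)=\sE_2(q(X))/F(X),\qquad f=(F,G)^t .
\]
Since $(1-864X)^2=1-1728/j$, we have $\sE_6=(1-864X)F^6$.
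Ramanujan's differential equations then give $q\,dX/dq=\delta(X)F^2$ and
\begin{equation}\label{eq:system}
\frac{df}{dX}=\Gamma f,\qquad
\Gamma=\frac1{12\,\delta(X)}\begin{pmatrix}864X-1&1\\-1&1-864X\end{pmatrix}.
\end{equation}
Eliminating $G$ yields $(\delta F')'=60F$, so
\[
F={}_2F_1\bigl(\tfrac16,\tfrac56;1;432X\bigr)=\sum_{n\geq0}\frac{(6n)!}{(3n)!\,(2n)!\,n!}X^n .
\]
Hence $F$, $1/F$ and $G$ lie in $\ZZ[[X]]$.

Fix $r_\infty>0$ such that $4r_\infty<1/432$, the series $F$, $1/F$, $G$ and $q(X)$ converge absolutely for $\abs X\leq4r_\infty$, and $\abs{q(X)}\leq e^{-2\pi}$ on this disc.
Put $r_v=r_\infty$ for archimedean~$v$ and $r_v=1$ otherwise.

Define $\Gamma_0=I$ and $(k+1)\Gamma_{k+1}=d\Gamma_k/dX+\Gamma_k\Gamma$.
If $\delta(x)\neq0$, then
\[
Y_x(X)=\sum_{k\geq0}\Gamma_k(x)(X-x)^k
\]
is the fundamental solution of~\eqref{eq:system} with $Y_x(x)=I$.
Its determinant is~$1$ because $\Gamma$ has trace zero.

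\begin{lemma}\label{lem:system}
There is an absolute constant $c_0\geq1$ such that:
\begin{enumerate}[(a)]
\item the monodromy group of~\eqref{eq:system} is Zariski dense in $\SL_2$;
\item each entry of $\delta^k\Gamma_k$ is a polynomial in $\QQ[X]$ of degree at most~$k$, and the absolute values of its coefficients have sum at most~$c_0^k$;
\item for each $D\geq1$, there is a positive integer $m_D\leq c_0^D$ such that $m_D\delta^k\Gamma_k$ has entries in $\ZZ[X]$ for all $k\leq D$.
\end{enumerate}
\end{lemma}

\begin{proof}
The hypergeometric equation with parameters $(\frac16,\frac56;1)$ is irreducible, and its local monodromy at~$0$ is a non-trivial unipotent matrix.
This gives~(a).
Part~(b) follows by induction, since $T_k=\delta^k\Gamma_k$ satisfies
\[
(k+1)T_{k+1}=\delta\,T_k'-k\delta'T_k+T_k\cdot\delta\Gamma .
\]
Part~(c) is Galochkin's condition.
By Chudnovsky's theorem (see \cite[Ch.~VI]{And89} or \cite[Ch.~VIII]{DGS94}), it holds for any system over $\QQ(X)$ having a solution whose entries are G-functions linearly independent over $\QQ(X)$.
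The vector $f$ is such a solution, by irreducibility.
\end{proof}

\subsection{Auxiliary polynomials}

Write $\mathbf X=(X_1,X_2)$ and $B=(\AAA^1\setminus\{0,1/432\})^2$.
Let $A=(A_{ij})$ be a $2\times2$ matrix of indeterminates and let
\[
\cA=\ZZ[A_{11},A_{12},A_{21},A_{22}]/(\det A-1).
\]
The monomials not divisible by $A_{12}A_{21}$ form a $\ZZ$-basis of~$\cA$, and coefficients are always taken with respect to this basis.
Let $\cA_L$ be the span of the monomials of degree at most~$L$.
Its rank is $\mu(L)=\sum_{i=0}^{L}(i+1)^2$, so
\begin{equation}\label{eq:mu}
\mu(L)\geq\tfrac13(L+1)^3,\qquad \mu(2L)\leq8\mu(L).
\end{equation}
Exactly $(L+1)^2$ of the basis monomials of~$\cA_L$ are not divisible by~$A_{11}$.

Let $\cP(D,L)$ be the set of elements of $\cA_L[\mathbf X]$ of degree less than~$D$ in each of $X_1$ and~$X_2$.
It is a free $\ZZ$-module of rank $\mu(L)D^2$.

For $z=(x_1,x_2)\in B(\Qbar)$, $a\in\SL_2(\Qbar)$ and $P\in\cP(D,L)$, put
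\[
A^{z,a}=Y_{x_1}(X_1)^{-t}\,a\,Y_{x_2}(X_2)^{-1},\qquad
P^{z,a}=P(\mathbf X,A^{z,a})\in\Qbar[[\mathbf X-z]].
\]
Here the exponent $-t$ denotes the inverse transpose.
We write $\ord_z$ for the total order of vanishing at~$z$.

\subsection{The bilinear form}

The relations which we study involve the series
\[
\Theta(\mathbf X,A)=f(X_1)^t\,A\,f(X_2).
\]
If $\abs z_v<r_v$, then $\Theta_v(z,a)$ denotes its $v$-adic value at $(z,a)$.
We omit $v$ for the place given by $\Qbar\subset\CC$.

It is convenient to change coordinates so that $\Theta$ becomes~$A_{11}$.
The matrix
\[
U=\begin{pmatrix}1/F&0\\-G&F\end{pmatrix}\in\SL_2(\ZZ[[X]])
\]
satisfies $Uf=(1,0)^t$.
For $P\in\cP(D,L)$, define
\[
\widetilde P=P\bigl(\mathbf X,\,U(X_1)^tA\,U(X_2)\bigr)\in\cA_L[[\mathbf X]].
\]
If $\abs z_v<r_v$, we may expand $U(X_1)$ and $U(X_2)$ $v$-adically around~$z$ and put $\widetilde A^{z,a}=U(X_1)^{-t}A^{z,a}U(X_2)^{-1}$.
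The expansion of $f$ around~$x_i$ is $Y_{x_i}(X)f(x_i)$.
Therefore, in $\CC_v[[\mathbf X-z]]$,
\begin{equation}\label{eq:flat}
P^{z,a}=\widetilde P(\mathbf X,\widetilde A^{z,a}),\qquad
\widetilde A^{z,a}_{11}=\Theta_v(z,a).
\end{equation}
In particular, the series $\widetilde A^{z,a}_{11}$ is constant.

For $Q=\sum_\beta Q_\beta\mathbf X^\beta\in\cA_L[[\mathbf X]]$, put $\norm Q_*=\sum_\beta\abs{Q_\beta}(4r_\infty)^{\beta_1+\beta_2}$, where $\abs{Q_\beta}$ is the largest absolute value of a coefficient of~$Q_\beta$.
This is submultiplicative up to a factor depending on the degrees in~$A$.
Hence
\begin{equation}\label{eq:star}
\norm{\widetilde P}_*\ll_L D^2e^{h(P)}\quad\text{for }P\in\cP(D,L).
\end{equation}

\section{Relations attached to an isogeny}\label{sec:relations}

In this section, we show that an isogeny determines the value of~$\Theta$ at every place where both curves are close to the cusp.
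Relations of this kind appear in \cite{DO25}, and a height bound like (i) below appears in \cite{Pap26}.

For $\delta(x)\neq0$, let $\cE_x$ be the elliptic curve
\[
y^2=4u^3-\tfrac1{12}u+\tfrac1{216}(1-864x).
\]
Its $j$-invariant is $1/\delta(x)$.

\begin{proposition}\label{prop:relations}
Let $z=(x_1,x_2)\in B(\Qbar)$ and suppose that there is an isogeny $\phi\colon\cE_{x_1}\to\cE_{x_2}$ of degree~$N$.
Then there exist an extension $K/\QQ(z)$ of degree at most~$24$ and a matrix $a\in\SL_2(K)$ such that, with absolute implied constants:
\begin{enumerate}[(i)]
\item $h(a)\ll h(z)+\log(2N)$;
\item if $v$ is non-archimedean and $\abs z_v<r_v$, then $\Theta_v(z,a)=0$;
\item if $v$ is archimedean and $\abs z_v<r_v$, then $\abs a_v\ll N^3$ and
\[
\Theta_v(z,a)^2=-\frac{36\,n_v^2}{N\pi^2}\quad\text{for some }n_v\in\ZZ\text{ with }n_v^2\leq N .
\]
\end{enumerate}
\end{proposition}

\subsection{Construction of the matrix}

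The Galois group of $\QQ(z)$ acts on $\Hom(\cE_{x_1},\cE_{x_2})$ through a finite subgroup of $\GL_1(\ZZ)$ or $\GL_2(\ZZ)$.
So $\phi$ is defined over an extension of degree at most~$12$.
Let $K$ be obtained by also adjoining~$\sqrt N$.

Define $\alpha$ by $\phi^*(du/y)=\alpha\,du/y$, and let $\sigma=\sum u(T)$, summed over the non-zero points $T\in\ker\phi$.
Comparing poles and constant terms at the origin gives V\'elu's formula
\begin{equation}\label{eq:velu}
\alpha^2\,u(\phi(P))=\sum_{T\in\ker\phi}u(P+T)-\sigma .
\end{equation}
The Weierstrass function of $\cE_x$ satisfies $\wp(w)=w^{-2}+w^2/240+\dotsb$ and $\wp''=6\wp^2-\frac1{24}$.
Hence the terms of order two in~\eqref{eq:velu} give
\begin{equation}\label{eq:alpha}
\alpha^4=1-5(N-1)+720\sum_{T\neq0}u(T)^2 .
\end{equation}
We take
\[
a=\frac1{\sqrt N}\begin{pmatrix}12\sigma/\alpha&\alpha\\-N/\alpha&0\end{pmatrix}.
\]
If $\abs z_v<r_v$ and $F_i$, $G_i$ denote the $v$-adic values of $F$, $G$ at~$x_i$, then
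\begin{equation}\label{eq:theta}
\sqrt N\,\Theta_v(z,a)=\alpha^{-1}(12\sigma F_1-NG_1)F_2+\alpha F_1G_2 .
\end{equation}

\subsection{Height of the matrix}

Let $T\neq0$ be an $N$-torsion point of~$\cE_{x_1}$.
In the coordinate $u_1=12u$, the curve is $432y^2=u_1^3-3u_1+2(1-864x_1)$.
The square of the $N$-th division polynomial has leading coefficient~$N^2$, so $12N^2u(T)$ is integral over $\ZZ[x_1]$.

At an archimedean place, let $\omega$ be a shortest non-zero period of~$\cE_{x_1}$.
A lift of~$T$ to~$\CC$ has distance at least $\abs\omega/N$ from the period lattice, so $\abs{u(T)}_v\ll N^2\abs\omega^{-2}$.
Since $\max\{\abs{\sE_4},\abs{\sE_6}\}$ is bounded below on the standard fundamental domain, $\abs\omega^{-2}\ll\max\{1,\abs{x_1}_v\}$.

Thus the tuple of all the $u(T)$ has height at most $h(x_1)+O(\log 2N)$.
Together with~\eqref{eq:alpha}, this proves~(i).
At an archimedean place with $\abs z_v<r_v$, we also get $\abs\sigma_v\ll N^3$ and $\abs\alpha_v\ll N^{5/4}$.
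The same argument for the dual isogeny gives $\abs{N/\alpha}_v\ll N^{5/4}$.
Hence $\abs a_v\ll N^3$.

\subsection{Non-archimedean places}

Suppose that $\abs z_v<r_v$ and let $q_i$ be the $v$-adic value of $q(X)$ at~$x_i$.
The Tate uniformisation $\CC_v^\times/q_i^\ZZ\to\cE_{x_i}(\CC_v)$ is given by
\begin{equation}\label{eq:tate}
u=\frac{G_i}{12F_i}+\frac1{F_i^2}\sum_{k\in\ZZ}\frac{q_i^kt}{(1-q_i^kt)^2},\qquad
\frac{du}{y}=F_i\,\frac{dt}t .
\end{equation}
If $v$ is non-archimedean, then $\phi$ lifts to $t\mapsto t^m$ for some non-zero integer~$m$ \cite{Tat95}.
Expand both sides of~\eqref{eq:velu} as Laurent series in~$t$ on a circle containing no poles.
For $\abs w_v\neq1$, the function $w/(1-w)^2$ expands either in positive powers of~$w$ or in negative powers of~$w$.
So the sums in~\eqref{eq:tate} contribute nothing to the constant terms, and
\[
\alpha^2\frac{G_2}{12F_2}=N\frac{G_1}{12F_1}-\sigma .
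\]
By~\eqref{eq:theta}, this is~(ii).

\subsection{Archimedean places}

If $v$ is archimedean, write $q_i=e^{2\pi i\tau_i}$, so that $\Imag\tau_i\geq1$.
By~\eqref{eq:tate}, the period lattice of $\cE_{x_i}$ is $\Lambda_i=\omega_i(\ZZ+\ZZ\tau_i)$ with $\omega_i=2\pi iF_i$.
For $\lambda\in\Lambda_i$, let $\eta_i(\lambda)$ be the integral of $-u\,du/y$ over the corresponding cycle.
Equations \eqref{eq:tate} and~\eqref{eq:velu} give
\[
\eta_i(\omega_i)=-2\pi i\,G_i/12,\qquad
\alpha\,\eta_2(\alpha\omega_1)=N\eta_1(\omega_1)+\sigma\omega_1 .
\]
By Legendre's relation,
\[
\eta_2(\alpha\omega_1)\,\omega_2-\eta_2(\omega_2)\,\alpha\omega_1=2\pi i\,n_v,
\]
where $n_v$ is, up to sign, the intersection number of $\alpha\omega_1$ and $\omega_2$ in~$\Lambda_2$.
Comparing with~\eqref{eq:theta}, we obtain $\sqrt N\,\Theta_v(z,a)=6n_v/\pi i$.

Finally, $\abs{\omega_2}^2\leq\covol\Lambda_2$ and $\abs{\alpha\omega_1}^2\leq\covol(\alpha\Lambda_1)=N\covol\Lambda_2$.
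Therefore $\abs{n_v}\leq\abs{\alpha\omega_1}\abs{\omega_2}/\covol\Lambda_2\leq\sqrt N$.
This completes the proof of Proposition~\ref{prop:relations}. \qed

\section{A zero estimate}\label{sec:zero}

In this section, we bound the order of vanishing of the series~$P^{z,a}$.
It is essential that the exceptional set below does not depend on $D$, $a$ or~$\ell$.

\begin{proposition}\label{prop:zero}
Let $M,L,C\in\ZZ_{\geq1}$.
There exist an integer $D_0$ and a proper Zariski closed subset $Z\subset\AAA^2_{\Qbar}$ with the following property.
Let $D\geq D_0$ and let $P_1,\dotsc,P_M\in\cP(D,L)$ have height at most~$CD$.
Let $z\in B(\Qbar)\setminus Z$, $a\in\SL_2(\Qbar)$ and $\ell\in\Qbar^M$.
If
\[
\ord_z\bigl(\ell_1P_1^{z,a}+\dotsb+\ell_MP_M^{z,a}\bigr)>D,
\]
then $\ell_1P_1+\dotsb+\ell_MP_M=0$.
\end{proposition}

\subsection{Multiplicities of polynomials of small height}

\begin{lemma}\label{lem:multiplicity}
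For each $C\geq1$, there is a proper Zariski closed subset $Z\subset\AAA^2_{\Qbar}$ with the following property.
If $m\in\ZZ_{\geq1}$ and $\Delta\in\ZZ[X_1,X_2]$ is non-zero, with degree and height at most~$Cm$, then $\ord_z\Delta<2m$ for all $z\notin Z$.
\end{lemma}

\begin{proof}
Implied constants in this proof depend only on~$C$.
The logarithmic Mahler measure is additive, is non-negative on non-zero integer polynomials, and differs from their height by $O(\deg)$ \cite[\S1.6]{BG06}.
Hence every factor of $\Delta$ in $\ZZ[X_1,X_2]$ has height $O(m)$.
Moreover, a non-constant irreducible factor which occurs with exponent at least~$m$ has degree and height $O(1)$.
There are only finitely many such polynomials, and we include their zero sets in~$Z$.
Removing these factors does not change $\ord_z\Delta$ for $z\notin Z$.
So we may assume that every non-constant irreducible factor has exponent less than~$m$.

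Suppose that $\ord_z\Delta\geq2m$, where $z=(x_1,x_2)$.
If the non-constant irreducible factor $Q$ has exponent~$g$, and $Q$ involves~$X_i$, then $Q$ does not divide $\partial_i^g\Delta$.
Consider the combinations
\[
\Delta^*=\sum_{\beta_1+\beta_2<m}c_\beta\,\frac{\partial^\beta\Delta}{\beta_1!\,\beta_2!} .
\]
The condition $Q\mid\Delta^*$ defines a proper linear subspace of the space of vectors $(c_\beta)$.
There are at most $Cm$ such subspaces, so we can avoid all of them with integers $0\leq c_\beta\leq Cm$.
Then $\Delta^*$ is coprime to $\Delta$ in $\QQ[X_1,X_2]$, has degree and height $O(m)$, and satisfies $\ord_z\Delta^*\geq m$.

The resultant of $\Delta$ and $\Delta^*$ with respect to~$X_2$ is a non-zero element of $\ZZ[X_1]$ with degree and height $O(m^2)$.
Its order at $x_1$ is at least the intersection multiplicity of $\Delta$ and $\Delta^*$ at~$z$, hence at least~$m^2$.
Using the Mahler measure again, the minimal polynomial of~$x_1$ has degree and height $O(1)$.
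Thus $z$ lies on one of finitely many lines, which we add to~$Z$.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:zero}}

Put $\varphi=\sum_i\ell_iP_i^{z,a}$.
Suppose first that $\varphi=0$.
Analytic continuation along a loop in the variable~$X_1$ replaces $a$ by $g^{-t}a$, where $g$ is a monodromy matrix.
By Lemma~\ref{lem:system}(a), the identity $\sum_i\ell_iP_i^{z,a}=0$ therefore holds for every $a\in\SL_2(\CC)$.
So $\sum_i\ell_iP_i$ vanishes on a non-empty open subset of $\CC^2\times\SL_2(\CC)$, and is zero.

It remains to show that, if $\varphi\neq0$ and $\ord_z\varphi>D$, then $z$ lies in a fixed proper closed set.
Extend $\partial_1,\partial_2$ to derivations $\nabla_1,\nabla_2$ of $\cA\otimes\QQ(\mathbf X)$ by
\[
\nabla_1A=-\Gamma(X_1)^tA,\qquad \nabla_2A=-A\,\Gamma(X_2).
\]
They are well defined because $\Gamma$ has trace zero.
They commute, preserve $\cA_L\otimes\QQ(\mathbf X)$, and have no poles on~$B$.

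Let $n=M\mu(L)$ and $P=(P_1,\dotsc,P_M)$.
Let $\rho\leq n$ be the dimension of the $\QQ(\mathbf X)$-span of all the $\nabla^\beta P$.
The span of the derivatives of order at most~$k$ grows strictly with~$k$ until it stabilises.
So we can choose a basis $p_1,\dotsc,p_\rho$ among the derivatives of order less than~$n$.

Write $\cO_z=\Qbar[[\mathbf X-z]]$.
Call an $\cO_z$-linear map $\psi\colon(\cA_L\otimes\cO_z)^M\to\cO_z$ a \emph{solution} if $\psi\circ\nabla_i=\partial_i\circ\psi$ for $i=1,2$.
The solutions form a $\Qbar$-vector space of dimension~$n$, and any basis of this space gives an isomorphism $(\cA_L\otimes\cO_z)^M\to\cO_z^n$.
One solution is $\psi_1\colon(Q_i)\mapsto\sum_i\ell_iQ_i(\mathbf X,A^{z,a})$, and $\psi_1(P)=\varphi$.

For finitely many power series, the rank of the matrix of all their partial derivatives equals the dimension of their span over the constants (the generalised Wronskian criterion).
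Since $\partial^\beta\psi(P)=\psi(\nabla^\beta P)$, the series $\psi(P)$ span a $\Qbar$-vector space of dimension~$\rho$.
As $\psi_1(P)\neq0$, we can extend $\psi_1$ to a basis $\psi_1,\dotsc,\psi_n$ of solutions such that $\psi_j(P)=0$ for $j>\rho$.

Let $W=(\psi_j(p_i))_{1\leq i,j\leq\rho}$.
The $\rho\times n$ matrix of coordinates of $p_1,\dotsc,p_\rho$ in the monomial basis is the product of $(W\ \ 0)$ with an element of $\GL_n(\cO_z)$.
Hence each of its $\rho\times\rho$ minors is divisible by $\det W$ in~$\cO_z$.
The first column of~$W$ consists of derivatives of $\varphi$ of order less than~$n$, so $\ord_z\det W\geq D-n$.

Choose a non-zero minor and multiply it by $(12\,\delta(X_1)\delta(X_2))^{n^2}$.
The result is a non-zero $\Delta\in\ZZ[X_1,X_2]$ with $\ord_z\Delta\geq D-n$, whose degree and height are $O_{M,L,C}(D)$.
For $D\geq4n$, Lemma~\ref{lem:multiplicity} with $m=\lfloor D/4\rfloor$ finishes the proof. \qed

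\section{Non-density of points at which there are relations}\label{sec:nondensity}

In this section, we prove that each of the two kinds of relation in Proposition~\ref{prop:relations} confines the point~$z$ to a proper Zariski closed set, provided that $z$ has bounded degree and is close enough to the origin.

\subsection{Statements}

The first theorem is a two-variable analogue of Bombieri's theorem on global relations \cite{Bom81}, for the form~$\Theta$.

\begin{theorem}\label{thm:vanishing}
Let $d\in\ZZ_{\geq1}$ and $\varepsilon>0$.
Consider the points $z\in B(K)$, where $[K:\QQ]\leq d$, for which there exist $a\in\SL_2(K)$ and a set $V$ of places of~$K$ such that:
\begin{enumerate}[(i)]
\item $\abs z_v<r_v$ and $\Theta_v(z,a)=0$ for all $v\in V$;
\item $\sum_{v\in V}d_v\log\abs z_v\leq-\varepsilon h(z)$.
\end{enumerate}
These points are not Zariski dense in~$\AAA^2$.
\end{theorem}

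The second theorem concerns relations which involve~$\pi$.

\begin{definition}
A \textbf{$(d,\varepsilon)$-formula} is a triple $(z,a,s)\in B(\Qbar)\times\SL_2(\Qbar)\times\QQ$ such that:
\begin{enumerate}[(i)]
\item $[\QQ(z,a):\QQ]\leq d$;
\item $\abs z<r_\infty$ and $\log\abs z\leq-\varepsilon h(z)$;
\item $h(a)\leq h(z)/\varepsilon$ and $h(s)+\log^+\abs a\leq h(z)^{1/2}$;
\item $s\,\Theta(z,a)^2=\pi^{-2}$.
\end{enumerate}
\end{definition}

\begin{theorem}\label{thm:pi}
Let $d\in\ZZ_{\geq1}$ and $\varepsilon>0$.
The points $z$ which occur in $(d,\varepsilon)$-formulae are not Zariski dense in~$\AAA^2$.
\end{theorem}

\subsection{Local estimates}

\begin{lemma}\label{lem:local}
Let $L,C,k\in\ZZ_{\geq1}$.
Let $K$ be a number field, $z\in B(K)$ and $a\in\SL_2(K)$, and let $D\geq\max\{1,h(a)\}$ be an integer.
There exist seminorms $\norm\cdot_v$ on $\CC_v[[\mathbf X-z]]$ and real numbers $\gamma_v\geq0$, almost all zero, with $\sum_vd_v\gamma_v=O(D)$, such that the following hold.
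\begin{enumerate}[(a)]
\item If $\varphi\in K[[\mathbf X-z]]$ and $\ord_z\varphi\leq D$, then
\[
\sum_vd_v\log\norm\varphi_v\geq-6Dh(z)-O(D).
\]
\item If $P\in\cP(D,L)$ and $h(P)\leq CD$, then for every~$v$,
\[
\log\norm{P^{z,a}}_v\leq2D\log^+\abs z_v+\gamma_v .
\]
\item If $Q\in\cA_L[[\mathbf X]]$ has no terms of degree less than $kD$ in~$\mathbf X$ and $\norm Q_*\leq e^{CD}$, then for every $v$ with $\abs z_v<r_v$,
\[
\log\norm{Q(\mathbf X,\widetilde A^{z,a})}_v\leq kD\log\abs z_v+\gamma_v .
\]
\end{enumerate}
The seminorms at non-archimedean places are ultrametric.
The implied constants depend only on $L$, $C$ and~$k$.
\end{lemma}

\begin{proof}
Let $c_v=1$ if $v$ is non-archimedean and $c_v=\max\{433,2c_0\}$ otherwise.
Put
\[
\rho_v=c_v^{-1}\min\Bigl\{1,\ \frac{\abs{\delta(x_1)}_v}{\max\{1,\abs{x_1}_v\}},\ \frac{\abs{\delta(x_2)}_v}{\max\{1,\abs{x_2}_v\}}\Bigr\}.
\]
Then $\rho_v\leq\min\{1,\abs{x_1}_v,\abs{x_2}_v\}$ and
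\[
\sum_vd_v\log(1/\rho_v)\leq\sum_{i=1}^2\bigl(h(\delta(x_i))+h(x_i)\bigr)+O(1)\leq6h(z)+O(1).
\]
For $\varphi=\sum\varphi_\beta(\mathbf X-z)^\beta$, consider the numbers $\abs{\varphi_\beta}_v\,\rho_v^{\beta_1+\beta_2}$ with $\beta_1+\beta_2\leq D$.
Let $\norm\varphi_v$ be their sum if $v$ is archimedean, and their maximum otherwise.
These seminorms are submultiplicative.
Part~(a) follows from the product formula, applied to a non-zero coefficient $\varphi_\beta$ with $\beta_1+\beta_2\leq D$.

In the rest of the proof, the first of each pair of bounds refers to archimedean places and the second to non-archimedean places.
The seminorm of $X_i$ is at most $2\abs z_v$ or $\abs z_v$.
By Lemma~\ref{lem:system}, the entries of $Y_{x_i}$ have seminorm at most $2$ or $\abs{m_D}_v^{-1}$.
The same holds for $Y_{x_i}^{-1}$, since $\det Y_{x_i}=1$.
So the entries of $A^{z,a}$ have seminorm at most
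\[
16\max\{1,\abs a_v\}\quad\text{or}\quad\abs{m_D}_v^{-2}\max\{1,\abs a_v\}.
\]
The logarithms of these bounds, weighted by~$d_v$, have sum $h(a)+2\log m_D+\log16=O(D)$.
This proves~(b).

If $\abs z_v<r_v$, then the entries of $U(X_i)^{-1}$ have seminorm $O(1)$ or at most~$1$.
Hence the entries of $\widetilde A^{z,a}$ satisfy the same bounds as those of~$A^{z,a}$, up to an absolute factor at archimedean places.
The coefficient in~$Q$ of each basis monomial of~$\cA_L$ is a series in $\ZZ[[\mathbf X]]$, whose expansion at~$z$ has seminorm at most
\[
e^{CD}(\abs z_v/2r_\infty)^{kD}\quad\text{or}\quad\abs z_v^{kD}.
\]
This proves~(c).
\end{proof}

\subsection{Proof of Theorem~\ref{thm:vanishing}}

Let $k=\lceil9/\varepsilon\rceil$ and $L=6k^2$.
Implied constants in this proof depend only on~$\varepsilon$.
For $P\in\cP(D,L)$, let $Q$ be the sum of those terms of $\widetilde P$ whose basis monomial is not divisible by~$A_{11}$.
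We require that $Q$ has no terms of degree less than $kD$ in~$\mathbf X$.

This imposes at most $k^2D^2(L+1)^2$ linear equations on the $\mu(L)D^2$ coefficients of~$P$.
By~\eqref{eq:mu}, there are at most half as many equations as unknowns.
By~\eqref{eq:star}, the equations have integer coefficients of size $e^{O(D)}$.
So, for every~$D$, Siegel's lemma gives a non-zero solution with $h(P)=O(D)$, and hence with $\norm Q_*\leq e^{O(D)}$.

Let $z$, $a$, $V$ be as in the theorem, and choose $D\geq\max\{D_0,h(a)\}$, where $D_0$ is given by Proposition~\ref{prop:zero} with $M=1$.
For $v\in V$, equation~\eqref{eq:flat} shows that $P^{z,a}=Q(\mathbf X,\widetilde A^{z,a})$.
If $\ord_zP^{z,a}\leq D$, then Lemma~\ref{lem:local} gives
\[
-6Dh(z)\leq2Dh(z)-kD\varepsilon h(z)+O(D),
\]
so $h(z)=O(1)$.
By Northcott's theorem, this leaves finitely many~$z$.
If $\ord_zP^{z,a}>D$, then $z$ lies in the closed set of Proposition~\ref{prop:zero}, because $P\neq0$. \qed

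\subsection{A consequence of one formula}

For the rest of this section, suppose for contradiction that the points occurring in $(d,\varepsilon)$-formulae are Zariski dense.
Put
\[
\vartheta=\pi^{-2},\qquad\omega=10d^2,\qquad k=\lceil(\omega+1)/\varepsilon\rceil .
\]
The next proposition concerns an algebraic vector which is very close to a subspace of small dimension defined over $\QQ(\vartheta)$.
It says that the entries of the vector satisfy a linear relation of small height.

\begin{proposition}\label{prop:subspace}
Let $M,\nu,g\in\ZZ_{\geq1}$ with $16k^2\nu\leq M$, and let $\lambda>0$.
There exists $\eta>0$ such that the following holds for all sufficiently large~$H$.
Let $\ell\in\Qbar^M$ and $c\in\CC^\nu$ be row vectors, and let $R$ be a $\nu\times M$ matrix over $\ZZ[T]$ with entries of degree at most~$g$.
Suppose that $[\QQ(\ell):\QQ]\leq d$ and
\[
h(\ell)\leq H,\qquad\abs c\leq e^H,\qquad h(R)\leq\eta H,\qquad\abs{\ell-cR(\vartheta)}\leq e^{-\omega H}.
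\]
Then there is a non-zero $p\in\ZZ^M$ with $\ell\cdot p=0$ and $h(p)\leq\lambda H$.
\end{proposition}

\begin{proof}
Let $(z,a,s)$ be a $(d,\varepsilon)$-formula with $h(z)\geq1$, to be chosen at the end of the proof.
Implied constants depend only on $d$, $\varepsilon$, $M$ and~$g$, and in particular not on this choice.
Put
\[
\eta=1/h(z),\qquad D=\lceil H/h(z)\rceil,\qquad L=2g .
\]
Then $h(R)\leq D$.
We take $H$ large enough that $D\geq\max\{h(a),h(s)\}$.

Let $s_0$ be the denominator of~$s$.
For a column vector $P\in\cP(D,L)^M$, put
\[
Q=s_0^g\,R(sA_{11}^2)\,\widetilde P\ \in\ \cA_{2L}[[\mathbf X]]^\nu .
\]
We require that $Q$ has no terms of degree less than $kD$ in~$\mathbf X$.
By~\eqref{eq:mu}, the number of equations is at most
\[
\nu\,\mu(2L)\,k^2D^2\leq\tfrac12M\mu(L)D^2 .
\]
Their coefficients are integers of size $e^{O(D)}$.
Siegel's lemma gives a non-zero solution with $h(P)\leq CD$, and with the entries of~$Q$ bounded by $e^{CD}$ in the norm $\norm\cdot_*$, for some integer $C=O(1)$.

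Let $\varphi=\ell\cdot P^{z,a}$ and $K=\QQ(z,a,\ell)$.
We apply Lemma~\ref{lem:local} with $2L$ in place of~$L$.
Let $v_0$ be the place of~$K$ given by $K\subset\CC$, so that $d_{v_0}\geq d^{-2}$.
At this place, \eqref{eq:flat} gives $s(\widetilde A_{11}^{z,a})^2=\vartheta$.
Therefore
\[
\varphi=\bigl(\ell-cR(\vartheta)\bigr)\cdot P^{z,a}+s_0^{-g}\,c\cdot Q(\mathbf X,\widetilde A^{z,a}).
\]
Since $kD\log\abs z\leq-k\varepsilon H\leq-(\omega+1)H$, parts (b) and~(c) of the lemma yield
\[
\log\norm\varphi_{v_0}\leq-\omega H+O(D).
\]
At every other place, part~(b) yields
\[
\log\norm\varphi_v\leq\log^+\abs\ell_v+2D\log^+\abs z_v+\gamma_v+\log^+\abs M_v .
\]
If $\ord_z\varphi\leq D$, then part~(a) and the inequality $d_{v_0}\omega\geq10$ give
\[
10H\leq H+8Dh(z)+O(D).
\]
As $Dh(z)\leq H+h(z)$, this implies
\begin{equation}\label{eq:contradiction}
H\leq8h(z)+C'\bigl(H/h(z)+1\bigr)
\end{equation}
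for some $C'=O(1)$.

We now choose the formula.
By Zariski density and Northcott's theorem, we can arrange that $h(z)\geq\max\{1,2C',2C/\lambda\}$ and that $z$ lies outside the closed set attached to $(M,L,C)$ by Proposition~\ref{prop:zero}.
For large~$H$, inequality~\eqref{eq:contradiction} is then false.
So $\ord_z\varphi>D$, and Proposition~\ref{prop:zero} shows that $\ell\cdot P=0$.

Let $p\in\ZZ^M$ be a non-zero coefficient of the vector-valued polynomial~$P$.
Then $\ell\cdot p=0$ and $h(p)\leq CD\leq2CH/h(z)\leq\lambda H$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:pi}}

Choose a sequence of $(d,\varepsilon)$-formulae $(w_i,b_i,s_i)$ such that $h_i:=h(w_i)\to\infty$.
We will apply Proposition~\ref{prop:subspace} to a vector of monomials in the entries of $w_i$ and~$b_i$.
The monomials must be chosen to satisfy no linear relation of height $o(h_i)$, and an ultrapower is a convenient way to arrange this.

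\subsubsection{The field of small numbers}

Fix a non-principal ultrafilter on the set of indices.
Limits, and the phrase ``almost all~$i$'', refer to this ultrafilter.
For an element $\xi=(\xi_i)$ of the corresponding ultrapower of~$\CC$, put
\[
\val(\xi)=\lim_i\frac{-\log\abs{\xi_i}}{h_i}\in[-\infty,\infty].
\]
Then $\cO=\{\xi:\val(\xi)\geq0\}$ is a ring, and $\{\xi:\val(\xi)\geq r\}$ is a proper ideal of~$\cO$ for each $r>0$.
The sequences of rational numbers with $\lim h(\xi_i)/h_i=0$ define a subfield $\FF\subset\cO$.

Mahler \cite{Mah32} proved that, for each~$g$, every non-zero $Q\in\ZZ[T]$ of degree at most~$g$ satisfies
\[
-\log\abs{Q(\pi)}\leq O_g(1+h(Q)).
\]
The same then holds for $\vartheta$ in place of~$\pi$.
After multiplication by an element of~$\FF^\times$, any non-zero $Q\in\FF[T]$ is represented by integer polynomials $Q_i$ of bounded degree with $\lim h(Q_i)/h_i=0$.
Hence $\val(Q(\vartheta))=0$.
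It follows that $\vartheta$ is transcendental over~$\FF$ and that $\FF(\vartheta)\subset\cO$.

Write $w=(w_i)$, $b=(b_i)$ and $s=(s_i)$.
By the definition of a formula, both entries of $w$ have $\val\geq\varepsilon$, the entries of~$b$ lie in~$\cO$, and $s\in\FF$.

\subsubsection{Choice of monomials}

Let $W_n\subset\cO$ be the $\FF$-span of the monomials of degree at most~$n$ in the six entries of $w$ and~$b$.
Its dimension $M(n)$ satisfies $1\leq M(n)\leq(n+1)^6$.
Fix an integer $t$ with
\begin{equation}\label{eq:t}
\varepsilon t>\omega(1+1/\varepsilon).
\end{equation}
There exists $n\geq1$ such that
\begin{equation}\label{eq:growth}
16k^2\,M((t+4)n)\leq n\,M(n).
\end{equation}
Otherwise we would have $M((t+4)^m)\geq(16k^2)^{-m}(t+4)^{m(m-1)/2}$ for all~$m$, contradicting the polynomial upper bound.

Fix such an~$n$ and let $M=M(n)$.
Let $\ell$ be a row vector of $M$ monomials of degree at most~$n$ which form an $\FF$-basis of~$W_n$.

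\subsubsection{Construction of a nearby subspace}

Let $J=\{\xi:\val(\xi)\geq\varepsilon tn\}$.
The quotient $\cO/J$ is a vector space over $\FF(\vartheta)$.
Let $V_m\subset\cO/J$ be the $\FF$-span of the monomials which have degree at most $2m$ in the entries of~$b$ and arbitrary degree in the entries of~$w$.
Monomials of degree at least $tn$ in~$w$ lie in~$J$, so
\[
\dim V_{2n}\leq M((t+4)n).
\]
The spaces $V_m$ increase with~$m$.
By~\eqref{eq:growth}, there is therefore an $m$ with $n<m\leq2n$ and
\begin{equation}\label{eq:jump}
\dim V_m-\dim V_{m-1}\leq M/16k^2 .
\end{equation}

Let $\Theta^{<}$ be the sum of the terms of $\Theta$ of degree less than $tn$ in~$\mathbf X$.
It has integer coefficients and is linear in~$A$.
We have
\[
\abs{\Theta(w_i,b_i)-\Theta^{<}(w_i,b_i)}\ll_{t,n}\abs{b_i}\,\abs{w_i}^{tn},
\]
so $\vartheta\equiv s\,\Theta^{<}(w,b)^2\pmod J$.
Consequently $\vartheta V_{m-1}\subset V_m$.

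Consider the $\FF(T)$-linear map
\[
V_{m-1}\otimes_\FF\FF(T)\to V_m\otimes_\FF\FF(T),\qquad
y\otimes1\mapsto y\otimes T-\vartheta y\otimes1 .
\]
It is injective, as one sees by clearing denominators and looking at the highest power of~$T$.
Its image is killed by the map $V_m\otimes_\FF\FF(T)\to\cO/J$ which substitutes $\vartheta$ for~$T$.
By~\eqref{eq:jump}, the $\FF(\vartheta)$-span of $V_m$ has dimension at most $M/16k^2$.

Let $\nu$ be the dimension of the $\FF(\vartheta)$-span of the image of $W_n$ in $\cO/J$.
This image contains~$1$ and is contained in~$V_m$, so $1\leq\nu\leq M/16k^2$.
Choose $c\in\cO^\nu$ lifting a basis of the span.
Then
\begin{equation}\label{eq:congruence}
\ell\equiv cR(\vartheta)\pmod J
\end{equation}
for some $\nu\times M$ matrix $R$ over $\FF(T)$.
After scaling $c$ by an element of $\FF(\vartheta)^\times$, we may assume that $R$ is represented by matrices $R_i$ over $\ZZ[T]$, of degree at most a fixed~$g\geq1$, with $\lim h(R_i)/h_i=0$.

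\subsubsection{Conclusion}

Let $\ell_i\in\Qbar^M$ be the vector of the chosen monomials evaluated at $(w_i,b_i)$, let $(c_i)$ represent~$c$, and put $H_i=(1+1/\varepsilon)nh_i$.
Then $[\QQ(\ell_i):\QQ]\leq d$ and
\[
h(\ell_i)\leq n\bigl(h(w_i)+h(b_i)\bigr)\leq H_i .
\]
For almost all~$i$ we have $\abs{c_i}\leq e^{H_i}$ and, by \eqref{eq:t} and~\eqref{eq:congruence},
\[
\abs{\ell_i-c_iR_i(\vartheta)}\leq e^{-\omega H_i}.
\]
Thus, for each $\lambda>0$, Proposition~\ref{prop:subspace} applies for almost all~$i$.

For almost all~$i$, we may therefore choose a non-zero $p_i\in\ZZ^M$ of least height with $\ell_i\cdot p_i=0$.
Since $\lambda$ is arbitrary, $\lim h(p_i)/h_i=0$.
So $(p_i)$ is a non-trivial $\FF$-linear relation between the entries of~$\ell$.
This contradicts the choice of~$\ell$ and proves Theorem~\ref{thm:pi}. \qed

\section{Application to isogenies}\label{sec:application}

In this section, we prove the results stated in the introduction.
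The proof of Theorem~\ref{thm:main} has two parts.
We first use section~\ref{sec:nondensity} to confine the pairs $(j,j')$ to finitely many curves, and then deal with each curve.

\subsection{Results used}

We need three theorems from the literature.
\begin{enumerate}[(A)]
\item (Masser and W\"ustholz \cite{MW90}.)
If $E$ and $E'$ are isogenous and $[\QQ(j,j'):\QQ]\leq d$, then the least degree $N$ of an isogeny $E\to E'$ satisfies $N\ll_d\max\{1,h(j)\}^4$.
\item (Pazuki \cite[Thm.~1.1]{Paz19}.)
If there is an isogeny $E\to E'$ of degree~$N$, then $\abs{h(j)-h(j')}\leq10+12\log N$.
\item (Cadoret and Tamagawa \cite[Thm.~1.1]{CT13}.)
Let $\mathcal C$ be a smooth geometrically connected curve over a number field, and consider a continuous $l$-adic representation of $\pi_1(\mathcal C)$.
Suppose that the image of the geometric fundamental group has perfect Lie algebra.
Then, for each~$d$, there are only finitely many closed points of degree at most~$d$ at which the image of the Galois group is not open in the image of $\pi_1(\mathcal C)$.
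\end{enumerate}

\subsection{Proof of Theorem~\ref{thm:main}}

Let $\Sigma\subset\AAA^2(\Qbar)$ be the set of pairs $(j,j')$ which satisfy the hypotheses of the theorem and have $h(j)\geq h_0$, where $h_0$ is sufficiently large in terms of $d$ and~$\varepsilon$.
By~(A), it suffices to treat these pairs.
For them, (A) and~(B) give
\begin{equation}\label{eq:heights}
\log(2N)\ll\log h(j),\qquad \tfrac12h(j)\leq h(j')\leq2h(j),
\end{equation}
where $N$ is the least degree of an isogeny.

\begin{proposition}\label{prop:nondense}
The set $\Sigma$ is not Zariski dense in~$\AAA^2$.
\end{proposition}

\begin{proof}
Let $(j,j')\in\Sigma$.
There are four points $z=(x_1,x_2)\in B(\Qbar)$ with $\delta(x_1)=1/j$ and $\delta(x_2)=1/j'$.
Each has degree at most~$4d$.
Since $\delta$ has degree~$2$, it follows from~\eqref{eq:heights} that each satisfies $\frac13h(j)\leq h(z)\leq2h(j)$.

If $\abs j_v>1$, then one root of $\delta(X)=1/j$ has absolute value $1/\abs j_v$ when $v$ is non-archimedean, and at most $2/\abs j_v$ when $v$ is archimedean.
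The same applies to~$j'$.
Summing over all places, we find that one of the four points satisfies
\begin{equation}\label{eq:proximity}
\sum_{v\,:\,\abs z_v<r_v}d_v\log\frac1{\abs z_v}\ \geq\ \tfrac14\kappa(j,j')-O(1)\ \geq\ \frac\varepsilon{10}\,h(z).
\end{equation}
Choose such a point for each element of~$\Sigma$.
It suffices to show that the chosen points are not Zariski dense.

Apply Proposition~\ref{prop:relations} to an isogeny $\cE_{x_1}\to\cE_{x_2}$ of degree~$N$.
We obtain a field $K$ of degree at most $96d$ and a matrix $a\in\SL_2(K)$.
Let $V$ be the set of places of~$K$ with $\abs z_v<r_v$ and $\Theta_v(z,a)=0$.
By Theorem~\ref{thm:vanishing}, the points for which $V$ contributes at least $\varepsilon h(z)/20$ to~\eqref{eq:proximity} are not Zariski dense.

For each of the remaining points, the places outside~$V$ contribute at least $\varepsilon h(z)/20$.
These places are archimedean, so their weights have sum at most~$1$.
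Hence one of them satisfies $\log\abs z_v\leq-\varepsilon h(z)/20$, and it has $n_v\neq0$.
Replace $(z,a)$ by a Galois conjugate, so that $v$ becomes the place given by $\Qbar\subset\CC$, and put $s=-N/36n_v^2$.
By Proposition~\ref{prop:relations} and~\eqref{eq:heights},
\[
s\,\Theta(z,a)^2=\pi^{-2},\qquad h(a)\ll h(z),\qquad h(s)+\log^+\abs a\ll\log h(z).
\]
Thus $(z,a,s)$ is a $(96d,\varepsilon')$-formula, for some $\varepsilon'>0$ depending only on $d$ and~$\varepsilon$.
By Theorem~\ref{thm:pi}, these conjugates lie in a proper closed subset of~$\AAA^2_{\Qbar}$.
That subset has only finitely many Galois conjugates, and their union contains the remaining points.
\end{proof}

By Proposition~\ref{prop:nondense}, $\Sigma$ lies in a finite union of irreducible curves over~$\Qbar$.
Let $\mathcal C$ be one of them.
We must bound $N$ on $\Sigma\cap\mathcal C$.
If a coordinate is constant on~$\mathcal C$, then $\Sigma\cap\mathcal C$ is finite, by~\eqref{eq:heights} and Northcott's theorem.

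Otherwise, remove finitely many points so that $\mathcal C$ is smooth and carries two elliptic schemes, defined over a number field, whose $j$-invariants are the two coordinates.
If their geometric generic fibres are isogenous, then some modular polynomial $\Phi_{N_0}$ vanishes on~$\mathcal C$, and $N\leq N_0$ at every point of~$\mathcal C$.

If they are not isogenous then, since neither is isotrivial, the geometric monodromy group on the product of the two $l$-adic Tate modules is open in $\SL_2(\ZZ_l)^2$ (by Goursat's lemma and \cite[\S4.4]{Del71}).
Its Lie algebra is perfect, of dimension~$6$.
At a point with isogenous fibres, the image of the Galois group has dimension at most~$4$.
So $\Sigma\cap\mathcal C$ is finite by~(C).
This proves Theorem~\ref{thm:main}. \qed

\subsection{Proof of Theorem~\ref{thm:imaginary}}

Let $E\to E'$ be a $K$-rational cyclic isogeny of degree~$N$.
Both $j$-invariants lie in~$\cO_K$, and $K$ has only one archimedean place.
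Hence
\[
h(j)=\log^+\abs j,\qquad h(j')=\log^+\abs{j'},\qquad\kappa(j,j')=\min\{h(j),h(j')\}.
\]
Theorem~\ref{thm:main} therefore applies with $d=2$ and $\varepsilon=1$, after exchanging $E$ and $E'$ if necessary.
If $E$ does not have CM, then $N$ is the least degree of an isogeny $E\to E'$, so $N\leq c(2,1)$.
This proves the second assertion.

There are only finitely many CM $j$-invariants of degree at most~$2$, by Heilbronn's theorem that class numbers of imaginary quadratic fields tend to infinity.
So, by Northcott's theorem, it remains to bound $\abs j$ for each fixed prime degree~$p$.
This is done in \cite[\S3]{LF16}, and here is a short argument.

Let $\tau$ and $\tau'$ be the points of the standard fundamental domain corresponding to $E$ and~$E'$.
Then $h(j)=2\pi\Imag\tau+O(1)$, and likewise for~$j'$.
The two points are related by an integer matrix of determinant~$p$.
If its lower left entry is non-zero, then $\Imag\tau\cdot\Imag\tau'\leq p$.
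Otherwise $\Imag\tau'=p^{\pm1}\Imag\tau$, and (B) gives $\Imag\tau\ll\log p$.
In both cases, $\abs j$ is bounded in terms of~$p$. \qed

\subsection{Proofs of the corollaries}

\begin{proof}[Proof of Corollary~\ref{cor:qcurves}]
Let $E$ be such a $\QQ$-curve, with a model over $K=\QQ(j)$, and let $\bar E$ be its conjugate.
We may assume that $E$ does not have CM.
A generator of $\Hom(E,\bar E)\cong\ZZ$ is preserved up to sign by the Galois group of~$K$, so its kernel is defined over~$K$.
This kernel is cyclic, and it is non-trivial because $j\neq\bar j$.
Thus $E$ has a $K$-rational isogeny of prime degree, and Theorem~\ref{thm:imaginary} applies.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:further}]
(i) Let $E'$ be the quotient by the subgroup, which is defined over a field of degree at most~$2d$.
At every archimedean place of this field, $\log^+\abs j_v=h(j)$.
Since $j'$ is integral, at least one such place has $\log^+\abs{j'}_v\geq h(j')$.
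Hence $\kappa(j,j')\geq\min\{h(j),h(j')\}/2d$, and the subgroup has order at most $c(2d,1/2d)$.

By the classification of subgroups of $\GL_2(\FF_p)$ \cite[\S2]{Ser72}, a subgroup which does not contain $\SL_2(\FF_p)$ and does not lie in the normaliser of a non-split Cartan subgroup has an orbit of size at most~$60$ on $\mathbb P^1(\FF_p)$.
So the second statement follows from the first with $d=60$.

(ii) In a CM field, $\abs{\bar j}_v=\abs j_v$ at every archimedean place.
Hence $\kappa(j,\bar j)=h(j)$, and Theorem~\ref{thm:main} applies with $\varepsilon=1$.

(iii) Suppose that there is a non-CM point, represented by $(E,\mathcal G)$ with $\mathcal G$ cyclic of order~$N$.
For $m\mid N$, let $j_m\in K$ be the $j$-invariant of $E/\mathcal G[m]$.
Each $j_m$ is $S$-integral, so there is a place $v\in S$ with $d_v\log^+\abs{j_m}_v\geq h(j_m)/s$.
Two distinct divisors $m$, $m'$ give the same place, and then
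\[
\kappa(j_m,j_{m'})\geq\min\{h(j_m),h(j_{m'})\}/s .
\]
The least degree of an isogeny between the two quotients is $mm'/\gcd(m,m')^2$, which is a divisor of~$N$ greater than~$1$.
By Theorem~\ref{thm:main} it is at most $c(d,1/s)$, contrary to the hypothesis on~$N$.
\end{proof}

\end{document}
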